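\documentclass[oribibl]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Local Computation Algorithms up to the Threshold of the Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We give a local computation algorithm for the Lov\'asz Local Lemma that works
under the hypothesis of the lemma itself. On instances of bounded degree that
satisfy $ep(d+1)\le 1$, or more generally Shearer's condition with any constant
slack, it answers each query with $O(\log n)$ probes, in time and space
$O(\log^2 n)$. The number of probes is optimal, and the slack cannot be removed.

As a consequence, we can locally $2$-color $k$-uniform hypergraphs, and satisfy
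$k$-CNF formulas, in which each constraint intersects $d\le 2^{k-1}/e-1$ others
(respectively, $d\le 2^k/e-1$). Polylogarithmic time was previously known only for
$d\le 2^{\alpha k}$ with $\alpha<1/3$, by an algorithm that uses linear memory.
For $k$-CNF our range is asymptotically the entire range in which a solution is
guaranteed to exist.
\end{abstract}

\section{Introduction}

\subsection{Background}
A \emph{local computation algorithm} (LCA) \cite{RTVX11} answers questions about
a solution to a large problem without computing the solution. It may inspect only
a small part of the input for each question, and yet all of its answers must fit
together into one valid output.

The Lov\'asz Local Lemma \cite{EL75} is a natural test for this model. If each of
$n$ bad events has probability at most $p$ and shares variables with at most $d$
others, and $ep(d+1)\le1$, then some assignment avoids all of them. The hypothesis
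is local, and one would like the assignment to be locally computable too.

The standard examples are $2$-coloring a $k$-uniform hypergraph and satisfying a
$k$-CNF formula, where the lemma allows $d$ to be of order $2^k$. The main theorem
of Mansour, Rubinstein, Vardi and Xie on these problems
\cite[Theorems 2 and 3]{MRVX12} is an LCA with time and space $O(\log^4n)$ when
$k\ge16\log d+19$, that is, for $d$ up to about $2^{k/16}$. Dorobisz and Kozik
\cite{DK23} asked for the largest $\alpha$ such that polylogarithmic time is
possible for $d\approx2^{\alpha k}$, and reached every $\alpha<1/3$. We show that
the answer is $\alpha=1$, with no loss even in the constant factor.

\subsection{Our results}
As in \cite{MRVX12,DK23}, the local parameters of the instance are constants and
$n$ grows. The terms below are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Fix $k,d,q$ and $\eps,c>0$. There is an $(O(\log^2n),O(\log^2n),n^{-c})$-LCA
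which, given a $(k,d,q)$-bounded instance that satisfies Shearer's condition with
slack $\eps$, provides query access to an assignment avoiding all the bad events.
It makes $O(\log n)$ probes per query, and is query oblivious and parallelizable.
In particular, such an LCA exists whenever $ep(d+1)\le1$.
\end{theorem}

\subsubsection{Hypergraph $2$-coloring}
We obtain these bounds whenever $e(d+1)\le2^{k-1}$. For large $k$ we go further,
to $d=\Theta(2^k\sqrt{k/\ln k})$, the order of the existence theorem of
Radhakrishnan and Srinivasan \cite{RS00}.

\subsubsection{$k$-CNF}
We obtain the same bounds whenever $e(d+1)\le2^k$, and also whenever each variable
occurs in at most $2^{k+1}/(e(k+1))$ clauses. If either limit is raised by a
suitable factor $1+O(1/\sqrt k)$, there are unsatisfiable formulas \cite{GST16}.

\subsubsection{Optimality}
Shearer's condition is the exact criterion for the local lemma, over general
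probability spaces, in terms of the dependency graph and the probabilities
\cite{She85}. A query oblivious LCA needs $\Omega(\log n)$ probes even when
$p\le2^{-d}$ \cite{BGR21}. Without slack it needs $\Omega(n)$ probes
(Appendix~\ref{app:lower}). We do not obtain a good dependence on $k$, $d$ and
$\eps$. Our hidden constants are very large, and we leave open whether they can
be made polynomial in $d$.

\subsection{Related work}
The first LCAs for these problems \cite{RTVX11,ARVX12} follow Beck's method
\cite{Bec91} of fixing most variables so that the rest fall into small
components. They require $\alpha<1/11$. The algorithm of \cite{DK23} for
$\alpha<1/3$ takes time $O(\log^2n)$, but it uses linear memory and its answers
depend on the order of the queries. Achlioptas, Gouleakis and Iliopoulos
\cite{AGI20} simulate the resampling algorithm of Moser and Tardos \cite{MT10}
in time $n^\beta$, where $\beta$ tends to $1$ as $\alpha$ tends to $1/2$.

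For general events, Brandt, Grunau and Rozho\v n \cite{BGR21} achieve
$O(\log n)$ probes under a \emph{polynomial criterion} $p\le(ed)^{-C}$, with $C$
a large constant. They adapt the distributed algorithm of Fischer and Ghaffari
\cite{FG17}; see \cite{GHMN26} for a correction to the analysis of the latter.
The LCA of Davies-Peck \cite{DP25} also assumes a polynomial criterion. So does
the recent $\mathrm{poly}(\log\log n)$-round distributed algorithm of Flin et
al.\ \cite{FGHMN26}, which handles unbounded degrees.

We use several ideas from earlier work. Forbidding all witnesses in a window of
sizes is due to Chandrasekaran, Goyal and Haeupler \cite{CGH13}. We count
witnesses as Kolipaka and Szegedy do \cite{KS11}, and exploit slack as in
\cite{HH17}. Solving one instance by way of a second, stronger one appears in
\cite{FG17,FGHMN26}. Resampling a randomly chosen part of a violated constraint
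is the partial resampling of Harris and Srinivasan \cite{HS19}. Erasing values
near a failure, while controlling conditional probabilities, appears in
\cite{GHK18,FGHMN26}. The new ingredients are to erase \emph{gradually}, and to
prepare for this by a resampling process that balances sums of conditional
probabilities.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes the model and recalls some standard facts.
Section~\ref{sec:light} gives an LCA for a class of instances that we call light.
Section~\ref{sec:amplify} converts any instance with slack to a light one, which
proves Theorem~\ref{thm:main}. Section~\ref{sec:apps} treats hypergraph
$2$-coloring and $k$-CNF. The appendix contains the lower bound.

\section{Preliminaries}\label{sec:prelim}

An \emph{instance} is a family $\cB$ of $n$ bad events over at most $kn$
independent variables. The variable $x$ has distribution $\mu_x$, and $\mu$ is the
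product distribution. The event $B$ is determined by a nonempty set $\vbl(B)$ of
variables and has probability $p_B$. We write $B\ni x$ for $x\in\vbl(B)$, and say
that two events \emph{meet} if they share a variable. The instance is
\emph{$(k,d,q)$-bounded}, where $d\ge1$, if every event has at most $k$ variables
and meets at most $d$ other events, and every variable has at most $q$ values,
whose probabilities are multiples of $1/q$.

Variables and events have names of $O(\log n)$ bits. A \emph{probe} to a variable
returns its distribution and the events that contain it. A probe to an event
returns its variables and its truth table. A \emph{$(t(n),s(n),\delta(n))$-LCA}
receives the name of a variable and returns a value, using $t(n)$ operations on
words of $O(\log n)$ bits and $s(n)$ bits of memory, including its random seed.
With probability at least $1-\delta(n)$, the answers to all possible queries form
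an assignment that avoids every bad event. Our LCAs keep nothing but the seed
between queries. Their answers therefore do not depend on the order of the queries
(they are \emph{query oblivious}) and can be computed simultaneously (they are
\emph{parallelizable}). We assume throughout that $n$ is large.

In the \emph{ordinary} dependency graph, distinct events are adjacent if they
meet. Two events \emph{agree} if for every shared variable $x$ there is a value
$a$ such that each of the two implies $x=a$. The \emph{lopsided} dependency graph
omits the edges between events that agree. Let $G$ be either graph, and let
$N[\cdot]$ denote closed neighborhoods in $G$. For $z\in\mathbb R^{\cB}$ and
$S\subseteq\cB$, put $z^S=\prod_{B\in S}z_B$ and
\[
 Z_S(z)=\sum_{I\subseteq S\text{ independent}}(-1)^{|I|}z^I .
\]
For $B\in S$ we have $Z_S=Z_{S\setminus\{B\}}-z_BZ_{S\setminus N[B]}$. The
instance satisfies \emph{Shearer's condition with slack $\eps$} if
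$Z_S\bigl(((1+\eps)p_B)_{B}\bigr)>0$ for all $S\subseteq\cB$. This holds if there
are $\beta_B\in[0,1)$ with
\begin{equation}\label{eq:lll}
 (1+\eps)p_B\le\beta_B\prod_{B'\in N[B]\setminus\{B\}}(1-\beta_{B'})
 \qquad\text{for all }B.
\end{equation}
Indeed, the recurrence and induction on $|S|$ then give
$Z_S\ge(1-\beta_B)Z_{S\setminus\{B\}}>0$. We use two special cases.
\begin{itemize}
\item[(L1)] If all $p_B\le p$ and $ep(d+1)\le1$, then (\ref{eq:lll}) holds with
$\beta_B=1/(d+1)$ and $1+\eps=e(1+1/d)^{-d}>1$.
\item[(L2)] If, for every $B$, the events that meet $B$ (including $B$) have total
probability at most $1/8$, then (\ref{eq:lll}) holds with $\beta_B=4p_B\le1/2$ and
$\eps=1$.
\end{itemize}

\begin{theorem}[\cite{MT10}]\label{thm:mt}
Suppose that (\ref{eq:lll}) holds for the ordinary graph. Start from a random
assignment and, while some event holds, resample the variables of such an event.
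The expected number of resamplings is at most $\sum_B\beta_B/(1-\beta_B)$.
\end{theorem}

We also need a standard counting bound, in the style of \cite{KP86}.

\begin{lemma}\label{lem:count}
Let $w,a$ be nonnegative functions on the vertices of a finite graph, with
$\sum_{u\sim v}w(u)e^{a(u)}\le a(v)$ for all $v$. Then the sum of
$\prod_{u\in S}w(u)$ over the connected sets $S\ni v$ is at most $w(v)e^{a(v)}$.
\end{lemma}
\begin{proof}
Let $\Sigma_m(v)$ be the sum restricted to $|S|\le m$, so $\Sigma_0(v)=0$. Every
component of $S\setminus\{v\}$ contains a neighbor of $v$. By induction,
$\Sigma_{m+1}(v)\le w(v)\prod_{u\sim v}(1+\Sigma_m(u))\le w(v)e^{a(v)}$. \qed
\end{proof}

\section{An LCA for light instances}\label{sec:light}

\subsection{The problem and the main lemma}
Consider a bounded instance in which every event has at most $K\ge2$ variables.
Join two variables if some event contains both, and let $\Delta\ge2$ bound the
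degrees of the resulting graph $\Gamma$. All distances in this section are
measured in $\Gamma$. A ball of radius $r$ has at most $\Delta^{r+1}$ variables.
Set
\begin{gather*}
 R=2K+3,\qquad T=\lceil(R+1)\ln\Delta\rceil+1,\qquad Q=15K\Delta^{R+4},\\
 \theta=\frac1{8KT},\qquad \omega=\frac1{1200K^4T^2}.
\end{gather*}
The instance is \emph{light} if $\sum_{A\ni y}\mu(A)\le\omega$ for every variable
$y$. What matters is that $1/\omega$ is polynomial in $K$ and $\ln\Delta$, so that
no power of the degree is lost.

\begin{lemma}\label{lem:light}
For bounded light instances, with any constant parameters, there is an LCA with
the guarantees of Theorem~\ref{thm:main}.
\end{lemma}

\subsection{Overview of the proof}
We compute a tentative assignment $\sigma$ within a constant radius, and then
repair it near the few places where it is unsatisfactory. The difficulty is at the
border of the repaired region. An event there keeps some of its values from
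$\sigma$ and loses the others, so its probability may become large.

We avoid having a sharp border. Each variable will be redrawn from a mixture of
its tentative value and its original distribution, with a proportion that changes
by at most $1/K$ between neighbors. An event then sees essentially one of only $K$
mixtures, and a single function $f_A(\sigma)$, of mean at most $eK\mu(A)$, bounds
its probability under all of them. It remains to choose $\sigma$ so that
$\sum_{A\ni y}f_A(\sigma)$ is small for almost every $y$. We do this by $T$ rounds
of resampling. A failure requires a long connected burst of resamplings, and we
show that such bursts form only small clusters.

\subsection{Balancing the loads}
Let $\mathbf 1_a$ be the point mass at $a$. For an assignment $\sigma$ and an
event $A$, define
\[
 f_A(\sigma)=\sum_{j=0}^{K-1}\ \Bigl(\bigotimes_{y\in\vbl(A)}
 \Bigl(\frac{j+1}K\,\mathbf 1_{\sigma_y}+\frac{K-j}K\,\mu_y\Bigr)\Bigr)(A).
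\]
Each factor is a measure of total mass $1+1/K$. For $\sigma\sim\mu$ the factors
are independent, with means $(1+1/K)\mu_y$. Hence
\begin{equation}\label{eq:mean}
 \E f_A\le K(1+1/K)^K\mu(A)\le eK\mu(A).
\end{equation}

Give each variable an independent uniform color in $\{1,\dots,Q\}$. A variable is
\emph{silent} if some variable with a smaller name, at distance at most $2$, has
the same color. Also draw independent values $\xi_y(0),\dots,\xi_y(T)$ from
$\mu_y$ for each $y$. Start with $\sigma_y=\xi_y(0)$, and perform the following
for $s=1,\dots,T$.

\begin{center}\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Round $s$}
\begin{enumerate}
\item Call an event \emph{fresh} if $s=1$, or if it meets an event selected in
round $s-1$.
\item The variables that are not silent take turns, in order of color. At its
turn, $y$ considers the fresh events $A\ni y$ that meet no event selected so far
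in this round. Let $L$ be the sum of their values $f_A(\sigma)$. If $L>\theta$,
then $y$ \emph{selects} one of them, choosing $A$ with probability
$f_A(\sigma)/L$.
\item Set $\sigma_z=\xi_z(s)$ for every variable $z$ of a selected event.
\end{enumerate}
\end{minipage}}\end{center}

Variables of one color that are not silent are at distance at least $3$, so their
turns do not interact. It follows that the events selected in one round have
disjoint variable sets. It also follows that the final $\sigma_y$ is determined by
the instance and the random choices within distance $O(QT)$ of $y$.

A \emph{triple} is $(y,A,s)$ with $A\ni y$ and $1\le s\le T$. It is a
\emph{selection} if $y$ selects $A$ in round $s$. Distinct triples are adjacent if
their events meet. A \emph{burst} is a connected component of the set of
selections, and it is \emph{long} if it has at least $T$ triples. The
\emph{support} of a set of triples is the set of variables of its events.

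From now on $\sigma$ is the final assignment. Call $y$ \emph{overloaded} if
$\sum_{A\ni y}f_A(\sigma)>1/(8K)$.

\begin{proposition}\label{prop:load}
An overloaded variable is silent, or is within distance $1$ of the support of a
long burst.
\end{proposition}
\begin{proof}
A selection in round $s>1$ is adjacent to a selection in round $s-1$. So every
selection in round $T$ lies in a long burst. Suppose that $y$ is not silent and
that no event containing $y$ meets an event selected in round $T$. We show that
$y$ is not overloaded.

For $A\ni y$, let $s(A)$ be the last round in which $A$ is fresh. Then $A$ meets
no event selected in rounds $s(A),\dots,T$. Thus $y$ considers $A$ at its turn in
round $s(A)$, and $f_A$ already has its final value at that time. Moreover, $y$
selects nothing at that turn, since the selected event would meet $A$. Hence, for
each $s$, the events $A\ni y$ with $s(A)=s$ contribute at most $\theta$. The total
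is at most $T\theta=1/(8K)$. \qed
\end{proof}

Give the triple $(y,A,s)$ the weight $\E f_A/\theta$. For a set $D$ of triples,
let $w(D)$ be the product of their weights.

\begin{proposition}\label{prop:burst}
For every fixed coloring and every set $D$ of triples, the probability that $D$ is
a union of bursts is at most $w(D)$.
\end{proposition}
\begin{proof}
We may assume that triples of $D$ from the same round have disjoint variable sets,
as otherwise the probability is zero. In particular, they belong to different
turns. Let $r(z,s)$ be the last round before $s$ in which $z$ lies in the event of
a triple of $D$, or $0$ if there is none. For $v=(y,A,s)\in D$, let $\phi_v$ be the
value of $f_A$ at $(\xi_z(r(z,s)))_{z\in\vbl(A)}$.

If $D$ is a union of bursts, it contains every selection whose event meets $A$.
So the following occurs for each $v\in D$: at the turn of $y$ in round $s$, the
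current value of $f_A$ is $\phi_v$, and $y$ selects $A$. Condition on $\xi$, which
fixes all the $\phi_v$. Given the history before the turn, this occurrence has
probability at most $\phi_v/\theta$, because $y$ selects only when $L>\theta$.
The probability that it occurs for all $v$ is thus at most
$\prod_{v\in D}\phi_v/\theta$.

If two triples of $D$, from rounds $s<s'$, both involve $z$, then
$r(z,s)<s\le r(z,s')$. Therefore the $\phi_v$ depend on disjoint sets of entries of
$\xi$. They are independent, and $\E\phi_v=\E f_A$. Averaging over $\xi$ gives the
claim. \qed
\end{proof}

\subsection{Erasing values gradually}
Let $F$ be the set of overloaded variables. Define
\[
 h(y)=\min\{K,\ \max\{0,\ \dist(y,F)-1\}\},\qquad
 \mu'_y=\frac{h(y)}K\,\mathbf 1_{\sigma_y}+\Bigl(1-\frac{h(y)}K\Bigr)\mu_y,
\]
and let $\mu'$ be the product of the $\mu'_y$. Call $y$ \emph{live} if $h(y)<K$,
that is, if $\dist(y,F)\le K$. Under $\mu'$, a variable that is not live is fixed
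to $\sigma_y$.

\begin{proposition}\label{prop:erase}
For every $\sigma$ and every $y$, we have $\sum_{A\ni y}\mu'(A)\le1/(8K)$.
\end{proposition}
\begin{proof}
If $y\in F$, then $h=0$ at $y$ and at its neighbors, so the sum is
$\sum_{A\ni y}\mu(A)\le\omega$. Suppose $y\notin F$. The variables of an event $A$
are pairwise adjacent, so on them $h$ takes values in $\{j,j+1\}$ for some
$0\le j\le K-1$. For each of these variables $z$ we have, as measures,
\[
 \mu'_z\le\frac{j+1}K\,\mathbf 1_{\sigma_z}+\frac{K-j}K\,\mu_z .
\]
Hence $\mu'(A)\le f_A(\sigma)$, and the claim follows because $y$ is not
overloaded. \qed
\end{proof}

An event with no live variable has $\mu'$-probability $0$ or $1$. By
Proposition~\ref{prop:erase} it is $0$, so $\sigma$ avoids the event. Any other
event has all its live variables in one component of the subgraph of $\Gamma$
induced by the live variables. Each such \emph{live component} therefore defines a
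separate instance, with distribution $\mu'$. By Proposition~\ref{prop:erase}, this
instance satisfies (L2).

\subsection{Bounding the size of a live component}

\begin{proposition}\label{prop:size}
For every variable $z$ and every $m>0$, the probability that $z$ lies in a live
component of size at least $K\Delta^{K+2}m$ is at most $e^{-m}$.
\end{proposition}
\begin{proof}
We define two kinds of \emph{defects}. The first is a connected set $D$ of at
least $T$ triples. It has size $|D|$ and weight $w(D)$, and it \emph{occurs} if it
is a burst. The second is a single variable. It is its own support, has size $1$
and weight $\Delta^3/Q$, and occurs if it is silent. The support of a defect $P$
has at most $K|P|$ variables.

Reveal the colors in order of name. Each variable is silent with conditional
probability at most $\Delta^3/Q$. Together with Proposition~\ref{prop:burst}, this
shows that any distinct defects all occur with probability at most the product of
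their weights.

We next bound the weight of the defects at a variable $u$. By (\ref{eq:mean}) and
lightness, the triples whose events contain $u$ have total weight at most
\[
 TK\cdot\frac{eK\omega}\theta=8eK^3T^2\omega\le\frac{e^{-4}}K .
\]
So the neighbors of any triple have total weight at most $e^{-4}$. Apply
Lemma~\ref{lem:count} to the graph of triples, with the weights multiplied by
$e^3$ and with $a\equiv1$. It shows that $\sum_Dw(D)e^{3|D|}\le1/K$, where $D$
ranges over the connected sets of triples with $u$ in their support. Keeping only
those with $|D|\ge T$, and adding the defect of the second kind, we get
\begin{equation}\label{eq:defects}
 \sum_{P:\ u\in\operatorname{supp}P}w(P)e^{2|P|}
 \le\frac{e^{-T}}K+\frac{e^2\Delta^3}Q\le\frac1{K\Delta^{R+1}} .
\end{equation}

Call two defects adjacent if their supports are within distance $R$. At most
$K|P|\Delta^{R+1}$ variables are within distance $R$ of the support of $P$. By
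(\ref{eq:defects}), Lemma~\ref{lem:count} therefore applies to the graph of
defects, with weights $w(P)e^{|P|}$ and $a(P)=|P|$. For a family $\cP$ of defects,
write $w(\cP)$ for the product of the weights and $\|\cP\|$ for the sum of the
sizes. Summing over the connected families that have a member whose support is
within distance $K+1$ of $z$, we obtain
\[
 \sum_{\cP}w(\cP)e^{\|\cP\|}\le\Delta^{K+2}\cdot\frac1{K\Delta^{R+1}}\le1 .
\]
With probability at least $1-e^{-m}$, then, no such family with $\|\cP\|\ge m$
consists entirely of defects that occur.

Finally, let $U$ be a live component containing $z$. By
Proposition~\ref{prop:load}, each variable of $U$ is within distance $K+1$ of the
support of a defect that occurs. Choose one such defect for each variable.
Adjacent variables receive equal or adjacent defects, since $R=2(K+1)+1$. The
chosen defects thus form a connected family $\cP$ as above, and
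$|U|\le K\Delta^{K+2}\|\cP\|$. \qed
\end{proof}

\subsection{The local algorithm}

\begin{proof}[of Lemma~\ref{lem:light}]
On query $z$, we compute $\sigma_z$ and $h(z)$ from a ball of constant radius. If
$z$ is not live, we return $\sigma_z$. Otherwise we find its live component $U$ by
breadth-first search, and abort if its size reaches $K\Delta^{K+2}(c+2)\ln n$. This
takes $O(\log n)$ probes. By Proposition~\ref{prop:size}, we abort with
probability at most $n^{-c-2}$.

We shorten the seed by limited independence, as in \cite{ARVX12,RV16}. All the
probabilities in the $T$ rounds are rationals with bounded denominators. So the
random choices of $y$ can be read from one uniform $\rho(y)\in\{0,\dots,M-1\}$,
for a constant $M$. The search reads $\rho$ at no more than $b=O(\log n)$
variables. Let $\pi=n^{O(1)}$ be a fixed prime that exceeds $n^{c+3}$ and all the
names. Let $g$ be a random polynomial of degree less than $b$ over
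$\mathbb F_\pi$, and use $\rho(y)=g(y)\bmod M$. The values of $g$ at $b$ distinct
points, even adaptively chosen ones, are independent and uniform. The probability
of aborting therefore grows by at most $bM/\pi\le n^{-c-2}$. Note that
Proposition~\ref{prop:erase} holds for every $\rho$.

It remains to solve the instance on $U$. It has $m=O(\log n)$ events and satisfies
(L2). By Theorem~\ref{thm:mt} and Markov's inequality, a trial of at most $2m$
resamplings from $\mu'$ succeeds with probability at least $1/2$. We sort $U$ and
its events by name, and keep the events that hold in a queue. A trial then takes
time $O(\log n)$ and uses $O(\log n)$ uniform symbols from an alphabet of constant
size. The seed contains such symbols for $\lceil(c+2)\log_2n\rceil$ trials,
independent of $g$ and shared by all the components. We return the value of $z$ in
the first successful trial. All variables of $U$ perform the same computation, so
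their answers are consistent.

A union bound over the $O(n)$ variables gives failure probability at most
$n^{-c}$. The $O(\log n)$ evaluations of $g$, the bookkeeping and the trials each
take time $O(\log^2n)$ in total. The seed and the working memory occupy
$O(\log^2n)$ bits. \qed
\end{proof}

\section{Converting instances with slack to light instances}\label{sec:amplify}

We now take an instance $\cB$ as in Theorem~\ref{thm:main}. The variables of the
new instance will be the random choices of the resampling algorithm, and its bad
events will say that the algorithm runs for too long at some place. Let $t$ be a
constant to be chosen, and put $\ell=(d+1)t$.

A \emph{table} $\tau$ has a column $(\tau_x(1),\dots,\tau_x(\ell+1))$ of values for
each variable $x$. Each column has a pointer, initially at its first entry. To
\emph{resample} $B$ is to advance the pointers of its variables. A word
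$B_1\cdots B_s$ is \emph{legal} for $\tau$ if, when we resample these events in
order, each holds for the current entries just before it is resampled. No entry is
tested twice. So if all the entries $\tau_x(i)\sim\mu_x$ are independent, a word of
length at most $\ell$ is legal with probability $\prod_ip_{B_i}$.

A \emph{witness} is a sequence $W=(I_1,\dots,I_r)$ of nonempty independent sets of
$G$, with $|I_1|=1$ and $I_{j+1}\subseteq N[I_j]$. Its \emph{root} is the event in
$I_1$. We put $|W|=\sum_j|I_j|$ and $z^W=\prod_jz^{I_j}$, and write $p^W$ for the
value of $z^W$ at $z_B=p_B$. The \emph{word} of $W$ lists $I_r,\dots,I_1$, each in
order of name.

\subsection{Counting witnesses}
We need to count the witnesses that contain a given event anywhere, and not only
at the root.

\begin{proposition}\label{prop:witness}
For every event $B$ and every $s\ge1$, the sum of $p^W$ over the witnesses of size
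$s$ that contain $B$ is at most $s(1+2/\eps)(1+\eps/2)^{-s}$.
\end{proposition}
\begin{proof}
For independent $I$, let $\Phi_I=z^IZ_{\cB\setminus N[I]}/Z_\cB$. For any $S$, we
have $\sum_Jz^JZ_{\cB\setminus N[J]}=Z_{\cB\setminus S}$, where $J$ ranges over the
independent subsets of $S$. Indeed, for independent $I'$, the coefficient of
$z^{I'}$ on the left is $\sum_{J\subseteq I'\cap S}(-1)^{|I'|-|J|}$. Hence
\[
 \Phi_\emptyset=1,\qquad
 \Phi_I=z^I\sum_{J\subseteq N[I]\text{ independent}}\Phi_J .
\]
Iterating this recurrence gives the identity of \cite{KS11},
\begin{equation}\label{eq:gf}
 \Phi_{\{B\}}=\sum_{W\text{ with root }B}z^W,
\end{equation}
as formal power series. At a point $z\ge0$ where all the $Z_S$ are positive, all
the $\Phi_J$ are nonnegative. There the same iteration shows that the right side
of (\ref{eq:gf}) is at most the left side.

Let $z^+_A=(1+\eps)p_A$ for all $A$. Let $z$ equal $z^+$, except that
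$z_B=(1+\eps/2)p_B$. For $S\ni B$ we have
\[
 Z_S(z)=Z_S(z^+)+\tfrac\eps2\,p_BZ_{S\setminus N[B]}(z^+).
\]
So all the $Z_S(z)$ are positive, and taking $S=\cB$ gives
$\Phi_{\{B\}}(z)\le1+2/\eps$. Since $z_A\ge(1+\eps/2)p_A$ for all $A$, it follows
that
\begin{equation}\label{eq:rooted}
 \sum_{|W|=s,\ \text{root }B}p^W\le(1+2/\eps)(1+\eps/2)^{-s}.
\end{equation}

Now $\Phi_{\{B\}}=-z_B\,\partial_B\ln Z_\cB$, where
$\partial_B=\partial/\partial z_B$. Therefore
$z_B\partial_B\Phi_{\{A\}}=z_A\partial_A\Phi_{\{B\}}$. Sum this over $A$, and
compare the terms of degree $s$ using (\ref{eq:gf}). If $n_B(W)$ is the number of
occurrences of $B$ in $W$, we get
\[
 \sum_{|W|=s}n_B(W)\,z^W=s\sum_{|W|=s,\ \text{root }B}z^W .
\]
The claim follows from (\ref{eq:rooted}). \qed
\end{proof}

\subsection{The light instance}
The new instance $\cB^*$ has one variable for each column $\tau_x$, with
independent entries from $\mu_x$. It also has a uniform label
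$\lambda_B\in\{1,\dots,\Lambda\}$ for each $B\in\cB$. Its bad events are:
\begin{enumerate}
\item for each witness $W$ with $t\le|W|\le\ell$, the event that the word of $W$ is
legal;
\item for each two distinct events $B,B'$ that meet, the event
$\lambda_B=\lambda_{B'}$.
\end{enumerate}

\begin{proposition}\label{prop:light}
There are constants $t$ and $\Lambda$, depending only on $k,d,\eps$, for which
$\cB^*$ is light.
\end{proposition}
\begin{proof}
The events of a witness form a connected set in $G$. So we may take $K=k\ell$ and
$\Delta=k(d+1)^\ell$, whatever $\Lambda$ is. As $t$ grows, $K=O(t)$ and $T=O(t^2)$,
and hence $\omega=\Omega(t^{-8})$.

An original variable lies in at most $d+1$ events. By
Proposition~\ref{prop:witness}, the events of $\cB^*$ that contain a given column
have total probability at most
\[
 (d+1)(1+2/\eps)\sum_{s\ge t}s(1+\eps/2)^{-s}.
\]
This decays exponentially in $t$, so we can fix $t$ for which it is at most
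$\omega$. The events that contain a given label have total probability at most
$d/\Lambda$, and we take $\Lambda=\lceil d/\omega\rceil$. \qed
\end{proof}

Given a solution $(\tau,\lambda)$ of $\cB^*$, perform $t$ \emph{sweeps}. In a
sweep, visit the events of $\cB$ in order of label, and resample each one that
holds when it is visited. Events with the same label do not meet, so their order
does not matter. Each pointer advances at most $(d+1)t=\ell$ times, so the table is
long enough.

\begin{proposition}\label{prop:decode}
After $t$ sweeps, the current entries avoid all the events of $\cB$.
\end{proposition}
\begin{proof}
The resampled events form a legal word $B_1B_2\cdots$. Let $\prec$ be the partial
order on its positions generated by the pairs $j\prec i$ with $j<i$ and
$B_j\in N[B_i]$. Put $D(i)=\{j:j\preceq i\}$.

Suppose that two consecutive events of a legal word are distinct and not adjacent.
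Then they either do not meet or agree. In the second case, the two entries that
they read in any shared column are equal. In both cases, exchanging them leaves
the word legal. Any two linear extensions of a partial order are connected by
exchanges of consecutive incomparable elements. So every linear extension of
$\prec$ gives a legal word.

We claim that $|D(i)|<t$ for all $i$. Otherwise, take the first $i$ with
$|D(i)|\ge t$. The set $D(i)\setminus\{i\}$ is the union of the sets $D(j)$, where
$j$ is the last occurrence before $i$ of an event of $N[B_i]$. Thus
$|D(i)|\le1+(d+1)(t-1)\le\ell$. Let $I_r$ consist of the events at those positions
$j\in D(i)$ for which the longest chain from $j$ to $i$ has $r$ elements. Positions
in the same layer are incomparable, and each position in layer $r+1$ has an equal
or adjacent event in layer $r$. So the layers form a witness $W$ of size $|D(i)|$.
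Some linear extension of $\prec$ begins with the word of $W$, and that word is
therefore legal. This contradicts the choice of $\tau$.

We also claim that $|D(i)|\ge s$ if position $i$ belongs to sweep $s$. We use
induction on $i$; the case $s=1$ is trivial. Let $s>1$ and $B=B_i$. At its visit in
sweep $s-1$, either $B$ was resampled or it did not hold. In the second case, a
later resampling of some event $B'$, before position $i$, changed $B$ from false
to true. Then $B'$ meets $B$. They do not agree, for otherwise every shared
variable would have the same value before that resampling (when $B'$ held) and
after it (when $B$ held). So in both cases there is a position $j\prec i$ in sweep
$s-1$ or $s$, and $|D(i)|\ge|D(j)|+1\ge s$.

By the two claims, nothing is resampled in sweep $t$. Thus no event holds. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
The instance $\cB^*$ is bounded, with constant parameters, and has $\Theta(n)$
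events. A probe to it can be answered with $O(1)$ probes to $\cB$. By
Proposition~\ref{prop:light} and Lemma~\ref{lem:light}, we have query access to a
solution of $\cB^*$. The sweeps consist of $t\Lambda$ parallel steps, so the final
value of a variable is determined by $O(1)$ nearby columns and labels. We query
these and simulate the sweeps. Correctness follows from
Proposition~\ref{prop:decode}, and the last sentence of the theorem follows from
(L1). \qed
\end{proof}

\begin{remark}
Everything except the solution of the live components has constant radius. These
components have size $N=O(\log n)$ and satisfy (L2), so the parallel algorithm of
\cite{MT10} solves them in $\mathrm{polylog}\,N$ rounds. Such an algorithm for a
locally checkable problem can be made deterministic with $\mathrm{polylog}\,N$
overhead \cite{GHK18,RG20}, and names of $O(\log n)$ bits cost a further factor of
at most $O(\log^*n)$ \cite{GGR21}. Hence the instances of Theorem~\ref{thm:main}
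can also be solved, with high probability, in $\mathrm{poly}(\log\log n)$ rounds of
the distributed LOCAL model.
\end{remark}

\section{Hypergraph $2$-coloring and $k$-CNF}\label{sec:apps}

Here $n$ is the number of hyperedges or clauses. Every clause has exactly $k$
distinct variables.

\begin{theorem}
Let $H$ be a $k$-uniform hypergraph in which every hyperedge intersects at most $d$
others. Suppose that either \emph{(a)} $e(d+1)\le2^{k-1}$, or \emph{(b)} $k$ is
sufficiently large and $d+1\le\frac1{20}2^k\sqrt{k/\ln k}$. Then there is an LCA
for a proper $2$-coloring of $H$ with the guarantees of Theorem~\ref{thm:main}.
\end{theorem}
\begin{proof}
For (a), use uniform colors, so that $p=2^{1-k}$.

For (b), we discretize the argument of Cherkashin and Kozik \cite{CK15}. Let
$\gamma=\lceil\ln k\rceil/k$. Each vertex receives a rank in $\{0,\dots,k+1\}$. The
ranks $0$ and $k+1$ have probability $(1-\gamma)/2$ each, and each \emph{middle}
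rank $1,\dots,k$ has probability $\gamma/k$. Order the vertices by rank, breaking
ties by name. A vertex is red if it has rank $k+1$, or if it has a middle rank and
is last in some hyperedge. Otherwise it is blue. Its color thus depends on $O(1)$
ranks. There are two kinds of bad events.
\begin{enumerate}
\item The ranks in a hyperedge are all $0$, or all $k+1$. This has probability at
most $2^{1-k}e^{-\gamma k}\le2^{1-k}/k$.
\item For an ordered pair of hyperedges with $E\cap E'=\{v\}$, the vertex $v$ has a
middle rank, is last in $E$ and is first in $E'$. Given that $v$ has rank $j$,
the probabilities of a rank at most $j$ and of a rank at least $j$ sum to
$1+\gamma/k$. So the event has probability at most
$\gamma((1+\gamma/k)/2)^{2k-2}\le8\gamma4^{-k}$ for large $k$.
\end{enumerate}
Suppose that none of these holds. Then the last vertex of every hyperedge is red.
If $E'$ were entirely red, its first vertex $v$ would have a middle rank and be
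last in some $E$. Then $E\cap E'=\{v\}$, a contradiction. So the coloring is
proper.

Each event involves at most two hyperedges. Hence the events that meet it have
total probability at most
\[
 2\bigl((d+1)2^{1-k}/k+2(d+1)^2\cdot8\gamma4^{-k}\bigr)\le\tfrac{32}{400}+o(1)
\]
as $k\to\infty$. For large $k$, (L2) holds and Theorem~\ref{thm:main} applies. \qed
\end{proof}

\begin{theorem}
Let $H$ be a $k$-CNF formula. Suppose that either \emph{(a)} every clause shares
variables with at most $d$ others and $e(d+1)\le2^k$, or \emph{(b)} $k\ge4$ and
every variable occurs in at most $s=\lfloor2^{k+1}/(e(k+1))\rfloor$ clauses. Then
there is an LCA for a satisfying assignment of $H$ with the guarantees of
Theorem~\ref{thm:main}.
\end{theorem}
\begin{proof}
For (a), use uniform values, so that $p=2^{-k}$.

For (b), we use the biased distribution of \cite{GST16} and check that it has
slack. Let $u(x)$ be the number of positive occurrences of $x$ divided by $s$, and
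let $u(\bar x)=1-u(x)$. A literal $l$ occurs in at most $u(l)s$ clauses. Make $l$
false with probability $\frac12\bigl(1+(1-2u(\bar l))/k\bigr)$. The values for $l$
and $\bar l$ sum to $1$, and they can be computed with $O(1)$ probes.

For a clause $C$, let $U=\sum_{l\in C}u(\bar l)$. The clause is violated with
probability $p_C\le e2^{-k}e^{-2U/k}$, and it has at most $Us$ neighbors in the
lopsided graph. Put $\beta=(1+\eps)e2^{-k}$. When $\eps=0$ we have $(k+1)\beta<1$,
since $k\ge4$, and so
\[
 \frac{s\beta}{1-\beta}\le\frac2{(k+1)(1-\beta)}<\frac2k .
\]
The inequality $s\beta/(1-\beta)<2/k$ persists for some $\eps=\eps(k)>0$. It gives
$(1-\beta)^s\ge e^{-2/k}$. Hence $(1+\eps)p_C\le\beta(1-\beta)^{Us}$, which implies
(\ref{eq:lll}). \qed
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGI20} D.~Achlioptas, T.~Gouleakis, and F.~Iliopoulos. Simple local
computation algorithms for the general Lov\'asz Local Lemma. In \emph{SPAA}, 2020.
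\bibitem{ARVX12} N.~Alon, R.~Rubinfeld, S.~Vardi, and N.~Xie. Space-efficient local
computation algorithms. In \emph{SODA}, 2012.
\bibitem{Bec91} J.~Beck. An algorithmic approach to the Lov\'asz Local Lemma.
\emph{Random Structures and Algorithms}, 2, 1991.
\bibitem{BGR21} S.~Brandt, C.~Grunau, and V.~Rozho\v n. The randomized local
computation complexity of the Lov\'asz Local Lemma. In \emph{PODC}, 2021.
\bibitem{CGH13} K.~Chandrasekaran, N.~Goyal, and B.~Haeupler. Deterministic
algorithms for the Lov\'asz Local Lemma. \emph{SIAM J. Comput.}, 42, 2013.
\bibitem{CK15} D.~Cherkashin and J.~Kozik. A note on random greedy coloring of
uniform hypergraphs. \emph{Random Structures and Algorithms}, 47, 2015.
\bibitem{DP25} P.~Davies-Peck. On the locality of the Lov\'asz Local Lemma. In
\emph{STOC}, 2025.
\bibitem{DK23} A.~Dorobisz and J.~Kozik. Local computation algorithms for
hypergraph coloring -- following Beck's approach. In \emph{ICALP}, 2023.
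arXiv:2305.02831.
\bibitem{EL75} P.~Erd\H os and L.~Lov\'asz. Problems and results on 3-chromatic
hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, 1975.
\bibitem{FG17} M.~Fischer and M.~Ghaffari. Sublogarithmic distributed algorithms
for Lov\'asz Local Lemma, and the complexity hierarchy. In \emph{DISC}, 2017.
\bibitem{FGHMN26} M.~Flin, M.~Ghaffari, M.~M. Halld\'orsson, Y.~Maus, and A.~Nolin.
LOCAL LLL in $\mathrm{poly}(\log\log n)$ rounds. arXiv:2610.17133, 2026.
\bibitem{GST16} H.~Gebauer, T.~Szab\'o, and G.~Tardos. The Local Lemma is
asymptotically tight for SAT. \emph{J. ACM}, 63, 2016.
\bibitem{GGR21} M.~Ghaffari, C.~Grunau, and V.~Rozho\v n. Improved deterministic
network decomposition. In \emph{SODA}, 2021.
\bibitem{GHMN26} M.~Ghaffari, M.~M. Halld\'orsson, Y.~Maus, and A.~Nolin. Robust
shattering arguments. arXiv:2606.27847, 2026.
\bibitem{GHK18} M.~Ghaffari, D.~G. Harris, and F.~Kuhn. On derandomizing local
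distributed algorithms. In \emph{FOCS}, 2018.
\bibitem{HH17} B.~Haeupler and D.~G. Harris. Parallel algorithms and concentration
bounds for the Lov\'asz Local Lemma via witness DAGs. \emph{ACM Trans. Algorithms},
13, 2017.
\bibitem{HS19} D.~G. Harris and A.~Srinivasan. The Moser--Tardos framework with
partial resampling. \emph{J. ACM}, 66, 2019.
\bibitem{KS11} K.~Kolipaka and M.~Szegedy. Moser and Tardos meet Lov\'asz. In
\emph{STOC}, 2011.
\bibitem{KP86} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer
models. \emph{Comm. Math. Phys.}, 103, 1986.
\bibitem{MRVX12} Y.~Mansour, A.~Rubinstein, S.~Vardi, and N.~Xie. Converting online
algorithms to local computation algorithms. In \emph{ICALP}, 2012. arXiv:1205.1312.
\bibitem{MT10} R.~A. Moser and G.~Tardos. A constructive proof of the general
Lov\'asz Local Lemma. \emph{J. ACM}, 57, 2010.
\bibitem{RS00} J.~Radhakrishnan and A.~Srinivasan. Improved bounds and algorithms
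for hypergraph 2-coloring. \emph{Random Structures and Algorithms}, 16, 2000.
\bibitem{RV16} O.~Reingold and S.~Vardi. New techniques and tighter bounds for
local computation algorithms. \emph{J. Comput. Syst. Sci.}, 82, 2016.
\bibitem{RG20} V.~Rozho\v n and M.~Ghaffari. Polylogarithmic-time deterministic
network decomposition and distributed derandomization. In \emph{STOC}, 2020.
\bibitem{RTVX11} R.~Rubinfeld, G.~Tamir, S.~Vardi, and N.~Xie. Fast local
computation algorithms. In \emph{ICS}, 2011.
\bibitem{She85} J.~B. Shearer. On a problem of Spencer. \emph{Combinatorica}, 5,
1985.
\end{thebibliography}

\appendix
\section{A lower bound without slack}\label{app:lower}

\begin{theorem}
An LCA that solves all $(2,2,2)$-bounded instances satisfying Shearer's condition
with $\eps=0$, with error probability at most $1/3$, needs $\Omega(n)$ probes.
\end{theorem}
\begin{proof}
Take uniform Boolean variables $x_1,\dots,x_n$ and the clauses
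$\bar x_i\vee x_{i+1}$, with indices modulo $n$. Let $H_i^+$ be the formula in
which the $i$th clause is replaced by the unit clause $x_{i+1}$, and $H_i^-$ the
one in which it is replaced by $\bar x_i$. The only solution of $H_i^+$ is all
true, and the only solution of $H_i^-$ is all false.

In both formulas, distinct bad events that meet are mutually exclusive. By
inclusion--exclusion, $Z_S((p_B)_B)$ is the probability that no event of $S$ holds.
This is positive, so Shearer's condition holds with $\eps=0$.

Suppose that an LCA makes at most $m$ probes. Fix its seed, and run it for at most
$m$ probes on the original cyclic formula, with first query $x_1$. For all but
$O(m)$ values of $i$, this run probes none of $x_i$, $x_{i+1}$ and the $i$th
clause. For these $i$ the LCA gives the same answer on $H_i^+$ and $H_i^-$, and
errs on one of them. Averaging over $i$, the sign and the seed, its error
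probability on some instance is at least $1/2-O(m/n)$. Hence $m=\Omega(n)$. \qed
\end{proof}

\end{document}
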